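\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\Q}}\newcommand{\OO}{\mathcal O}\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\fa}{\mathfrak a}\newcommand{\fl}{\mathfrak l}\newcommand{\fp}{\mathfrak p}
\newcommand{\Gal}{\operatorname{Gal}}\newcommand{\GL}{\operatorname{GL}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cG}{\mathcal G}\newcommand{\cE}{\mathcal E}\newcommand{\cT}{\mathcal T}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{On Bost--Connes systems, Shimura curves\\ and the limits of Complex Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
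For every CM field we obtain the full arithmetic subalgebra of the Bost--Connes system from automorphic functions on a tower of Shimura curves. We then show that no single scheme can replace this tower. For any number field $K$, the periodic points of a finite type scheme with commuting Frobenius lifts lie in a finite extension of the field $K^c$ given by classical Complex Multiplication. Hence they can generate $K^{ab}$ only if $K$ is $\Q$ or imaginary quadratic. This answers a question of Borger and de Smit.
\end{abstract}

\section{Introduction}

The system of Bost and Connes \cite{BC} has a rational subalgebra on which the ground states take values generating $\Q^{ab}$. This subalgebra comes from the torsion points of $\mathbb G_m$. We ask which other number fields admit such a geometric description, for the two kinds of geometry that have been proposed: Shimura varieties, and schemes with commuting Frobenius lifts.

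\subsection*{Background}

For a number field $K$ put $\cG=\Gal(K^{ab}/K)$ and
\[
Y_K=(\Oh_K\times\cG)/\Oh_K^\times,\qquad u\cdot(\rho,\gamma)=(u\rho,\gamma[u]^{-1}),
\]
where $[\cdot]$ is the Artin map. The BC-type system of Ha and Paugam \cite{HP} has algebra $C(Y_K)\rtimes I_K$, with $I_K$ the monoid of nonzero ideals. On $C(Y_K)$ its extremal $KMS_\infty$-states are the evaluations at the points $(1,\gamma)$, see \cite{LLN}.

Let $\cE_K$ be the $K$-algebra of locally constant functions $f:Y_K\to K^{ab}$ with
\begin{equation}\label{equiv}
f(\rho,\gamma\nu)=\nu^{-1}f(\rho,\gamma)\qquad(\nu\in\cG).
\end{equation}
This is the compatibility between symmetries and Galois action required of an arithmetic subalgebra. A $K$-subalgebra of $\cE_K$ is therefore a \textbf{partial arithmetic subalgebra} for $L/K$, in the sense of \cite{Y1}, if the values $f(1,\gamma)$ generate $L$.

Connes, Marcolli and Ramachandran \cite{CMR} reached $L=K^{ab}$ for imaginary quadratic $K$ with modular functions. For $K$ containing a CM field, Yalkinoglu \cite{Y1} used Siegel modular functions to reach the field $K^c$ studied by Wei \cite{Wei} and recalled in Section \ref{serre}. Later he showed that $\cE_K\rtimes I_K$ is a full arithmetic subalgebra for every $K$, and Neshveyev proved its uniqueness \cite{Y2}. That construction takes class field theory as its input and gives no geometric source for the functions. Uramoto proved that Fricke functions generate $\cE_K$ for imaginary quadratic $K$ \cite{U1}. For CM fields of higher degree he determined the subalgebra generated by theta quotients, which is a proper one \cite{U2}.

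The second kind of geometry is due to Borger and de Smit \cite{BdS}. By a \textbf{$\Lambda$-scheme} we mean a separated scheme $X$ of finite type over some $\OO_K[1/N]$ with commuting $\OO_K$-endomorphisms $\psi_\fl$, for the primes $\fl\nmid N$, such that $\psi_\fl$ induces the $\#(\OO_K/\fl)$-power Frobenius on the fibre $X_\fl$. We extend $\psi$ multiplicatively to ideals prime to $N$. A point of $X(\Qb)$ is \textbf{periodic} if its orbit under the $\psi_\fa$ is finite, and $K(X)$ denotes the field generated by all periodic points.

These notions include the finite type $\Lambda$-schemes and the $\mathfrak f$-periodic points of \cite{BdS}. An $\mathfrak f$-periodic point defines an equivariant map from the Deligne--Ribet monoid, which is $Y_K$ by \cite{Y2}, to $X(\Qb)$. Functions on $X$ then pull back to elements of $\cE_K$ with values in $K(X)$. Borger and de Smit obtain all of $\cE_K$ in this way for $\Q$ and for imaginary quadratic fields. Their question (Q4) asks whether $K(X)=K^{ab}$ can hold for any other field.

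\subsection*{Statement of our results}

\begin{theorem}\label{A}
Let $K$ contain a CM field and let $E$ be its maximal CM subfield.
\begin{itemize}
\item[(i)] If $K=E$, every element of $\cE_K$ is the restriction to CM points of a Fricke family of automorphic functions on a Shimura curve (see Section \ref{curve}). With the isometries attached to $I_K$, these restrictions generate the full arithmetic subalgebra.
\item[(ii)] In general the same functions give a partial arithmetic subalgebra for $KE^{ab}/K$. The degree $[KE^{ab}:K^c]$ is infinite unless $E$ is imaginary quadratic.
\item[(iii)] The field $KE^{ab}$ is optimal. If the connected centre of a Shimura datum splits over a CM field, and $x$ is a special point with reflex field in $K$, then all points $[x,g]$ are rational over $KE^{ab}$. The degree $[K^{ab}:KE^{ab}]$ is infinite unless $K=E$.
\end{itemize}
\end{theorem}

That CM points on Shimura curves generate the class fields of a CM field is due to Shimura \cite{Sh67,Sh70}. What (i) adds is that the whole space $Y_K$, with its non-invertible strata, embeds in the corresponding tower.

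One would like the same conclusion for every $K$, and from a single variety as in the two classical cases. Our main result shows that this is impossible and determines exactly how far a single variety can go. We write $K_m$ for the strict ray class field modulo $m$, and put $K^c=K\Q^{ab}$ if $K$ has no CM subfield.

\begin{theorem}\label{B}
Let $K$ be any number field. For every $\Lambda$-scheme $X$ there is an integer $m$ with
\[
K(X)\subset K^cK_m .
\]
Conversely, each field $K^cK_m$ is contained in some $K(X)$. Unless $K$ is $\Q$ or imaginary quadratic, $[K^{ab}:K(X)]$ is infinite for every $X$.
\end{theorem}

So the answer to (Q4) is no. In particular no $\Lambda$-scheme provides the replacement for CM elliptic curves over real quadratic fields that is asked for in \cite{Y3}. Behind Theorem \ref{B} lies a rigidity statement. Let $P_m$ be the group of totally positive $\alpha\in K^\times$ with $\alpha\equiv1\bmod m$.

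\begin{theorem}\label{C}
For every $\Lambda$-scheme $X$ there is a multiple $m$ of $N$ such that $\psi_{(\beta)}=\psi_{(\gamma)}$ on $X(\Qb)$ whenever $\beta,\gamma\in\OO_K\cap P_m$ have the same image in the Serre group of $K$.
\end{theorem}

The closest work we know is that of Ji, Song and Xie \cite{JSX}. They prove structure theorems for commuting polarized endomorphisms of normal projective varieties, and for abelian backward orbits. We do not use their results. Our $X$ need not be proper or normal, and the $\psi_\fl$ need not be finite.

We do not treat Frobenius lifts given only on a sparse set of primes, which \cite{BdS} also allows. Theorem \ref{B} also places no restriction on analytic approaches to Hilbert's twelfth problem such as \cite{DK,RW}.

\subsection*{Idea of our construction}

On a Siegel variety the Galois group acts on CM points through reflex norms, which factor through the Serre group. On a Shimura curve it acts through the identity map, so nothing is lost. This gives Theorem \ref{A}.

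For Theorem \ref{C} we find a periodic point $y$ near which $X$ is $p$-adically a formal torus, using the canonical coordinates of Katz and Mochizuki \cite{Ka,Mo}. A map $\psi_\fa$ fixing $y$ is then determined by its differential. The torsion points of the torus are periodic, and they yield an abelian $p$-adic Galois representation whose Frobenius elements are these differentials. As the differentials are algebraic, transcendence theory forces them to factor through the Serre group.

\subsection*{Notations and conventions}

Number fields lie in $\Qb\subset\C$. The Artin map $[\cdot]:\A_{K,f}^\times\to\cG$ sends uniformizers to arithmetic Frobenius elements. It is onto, and its kernel is the closure of the totally positive elements of $K^\times$. We write $[\fa]$ for Artin symbols of ideals. With $U_m=\{u\in\Oh_K^\times:u\equiv1\bmod m\}$ we have $[U_m]=\Gal(K^{ab}/K_m)$.

\section{On the two smallest kinds of example}

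Take $K=\Q(\zeta_5)$ and $p\equiv1\bmod5$. Order the factors of $\OO_K\otimes\Z_p=\Z_p^4$ so that complex conjugate ones are adjacent, and put $u=(a,a,a^{-1},a^{-1})$ with $a$ of order $p-1$. A CM type picks one embedding from each conjugate pair, so all reflex norms kill $u$. Thus $[u]$ fixes $K^c$, although it has order $p-1$ (see Lemma \ref{tori}). The Shimura curves of Section \ref{curve}, with $b=(\sqrt5-1)/2$, detect all these elements.

For $K=\Q(\sqrt5)$ the map to the Serre group is the norm. Theorem \ref{C} then says that $\psi_{(\beta)}=\psi_{(\beta')}$ for conjugate $\beta,\beta'\in\OO_K\cap P_m$. This is clear for $\mathbb G_m$ with $\psi_\fa(t)=t^{N\fa}$. The theorem says that no other $\Lambda$-scheme separates $\beta$ from $\beta'$, whereas ray class groups do.

\section{About the field $K^c$}\label{serre}

Let $T=T^K=\operatorname{Res}_{K/\Q}\mathbb G_m$, and let $T_0$ be the identity component of the Zariski closure of $\OO_K^\times$ in $T$. The Serre group is the quotient $\pi:T\to S=T/T_0$. Note that $T_0=1$ exactly when $K$ is $\Q$ or imaginary quadratic.

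We use the following standard facts \cite[Ch.~II]{Se}, \cite{MiCM}. The group $S(\Q)$ is discrete in $S(\A_f)$. If $K$ has no CM subfield, $\pi$ is the norm to $\mathbb G_m$. Otherwise $S(\R)$ is connected, the norm identifies $S$ with the Serre group of $E$, and finitely many reflex norms embed $S$ in a product of tori $T^{E_i}$ attached to CM fields \cite[\S3.2]{Y1}.

Put $S(\Q)^+=S(\Q)\cap S(\R)^+$. Then $\pi$ induces a continuous homomorphism $\cG\to S(\A_f)/S(\Q)^+$, and $K^c$ is the fixed field of its kernel. If $K$ contains a CM field, Shimura's reciprocity law identifies this with the field $KE^c$ generated by Siegel modular functions in \cite{Y1,Wei}.

\begin{lemma}\label{tori}
\begin{itemize}
\item[(a)] For sufficiently divisible $m$ we have $\Gal(K^{ab}/K^cK_m)=[U_m\cap T_0(\A_f)]$.
\item[(b)] If $T'\subset T$ is a nontrivial subtorus, $[U_m\cap T'(\A_f)]$ is infinite for every $m$.
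\item[(c)] Every $m$ has a multiple $m'$ with the following property. For $u\in U_{m'}\cap T_0(\A_f)$ and any multiple $f$ of $m$, there is $\alpha\in T_0(\Q)\cap P_m$ with $\alpha\equiv u\bmod f$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By discreteness, $\pi(U_m)\cap S(\Q)=1$ for sufficiently divisible $m$. For $u\in U_m$, the element $[u]$ then fixes $K^c$ if and only if $\pi(u)=1$.

(b) Let $p\nmid m$ split completely in $K$. Then $T'$ splits over $\Q_p$, so $T'(\Z_p)$ has an element $\zeta$ of order $p-1$. The kernel of $[\cdot]$ on $\Oh_K^\times$ is the closure of the totally positive units. By Chevalley's theorem \cite{Ch} this closure is their profinite completion, so its torsion consists of global roots of unity. The powers of $\zeta$ are trivial away from $p$. Hence $[\zeta]$ has order $p-1$, and $p$ can be arbitrarily large.

(c) Write the cocharacter group of $T_0$ as a quotient of a permutation module. This gives a surjection $T_1\to T_0$ with connected kernel, where $T_1$ is a product of tori $T^L$. By smoothness and Lang's theorem, $T_1(\A_f)\to T_0(\A_f)$ is open. So for suitable $m'$ the image of $T_1(\widehat\Z)$ contains $U_{m'}\cap T_0(\A_f)$. Lift $u$ to $T_1(\widehat\Z)$. Choose a point of $T_1(\Q)$ close to this lift at the primes dividing $f$ and close to $1$ at infinity, and let $\alpha$ be its image.
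\end{proof}

\section{Construction of our arithmetic subalgebra}\label{curve}

\subsection{A Shimura curve and a map}

Let $K$ be a CM field with maximal totally real subfield $F$. Choose $b\in\OO_F$ positive under the given embedding and negative under all others. Put
\[
B=K\oplus Kj,\qquad \OO_B=\OO_K\oplus\OO_Kj,\qquad j^2=b,\quad ja=\bar aj .
\]
The quaternion algebra $B$ is split at exactly one real place of $F$. Define
\[
x:\C^\times\to(K\otimes\R)^\times\subset(B\otimes\R)^\times,\qquad z\mapsto(z,1,\dots,1),
\]
where the first factor belongs to the given embedding of $K$. The conjugacy class of $x$ is $\mathbb H^\pm=\C-\R$, and the stabilizer of $x$ in $B^\times$ is $K^\times$.

Let $V_n=\{u\in\Oh_B^\times:u\equiv1\bmod n\}$. The curve
\[
M_n(\C)=B^\times\backslash\big(\mathbb H^\pm\times(B\otimes\A_f)^\times\big)/V_n
\]
has a canonical model over $F$ \cite{Sh70,De}, which we regard over $K$. The group $\Oh_B^\times/V_n=(\OO_B/n)^\times$ acts on it from the right. The point $x$ is special with reflex field $K$, and its reciprocity morphism is the identity of $T^K$. With the sign convention of \cite{Mi,Y1}, the reciprocity law reads
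\begin{equation}\label{rec}
[x,l\nu]=[\nu]^{-1}[x,l]\qquad(l,\nu\in\A_{K,f}^\times).
\end{equation}

A \textbf{Fricke family} of level $n$ is a family $(f_a)_{a\in\OO_B/n}$ of rational functions on $M_n$ over $K$, regular at all points $[x,l]$ with $l\in\A_{K,f}^\times$, such that
\[
f_{ua}(Pu^{-1})=f_a(P)\qquad(u\in\Oh_B^\times).
\]
Its \textbf{restriction} is the function $(\rho,[l])\mapsto f_\rho([x,l])$ on $Y_K$. By \eqref{rec} it lies in $\cE_K$.

Let $Z_n$ be the quotient of $(\OO_B/n)\times M_n$ by the action $u(a,P)=(ua,Pu^{-1})$. It is a quasi-projective curve over $K$, and Fricke families are rational functions on it. The space $Y_K$ is the limit of the finite sets
\[
Y_n=\big(\OO_K/n\times\Gal(K_n/K)\big)/(\OO_K/n)^\times .
\]
Let $\sigma\in\Gal(\Qb/K)$ act on $Y_n$ by $(\rho,\gamma)\mapsto(\rho,\gamma\sigma^{-1})$.

\begin{lemma}\label{embed}
The map $Y_n\to Z_n(\Qb)$, $(\rho,[l])\mapsto(\rho,[x,l])$, is Galois equivariant and injective.
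\end{lemma}

\begin{proof}
Equivariance is \eqref{rec}. Suppose that $(\rho,[l])$ and $(\rho',[l'])$ have the same image. Then there are $u\in\Oh_B^\times$, $k\in V_n$ and $\beta\in B^\times$ with
\[
\rho'\equiv u\rho\bmod n,\qquad \beta x=x,\qquad l'=\beta lu^{-1}k .
\]
The second condition gives $\beta\in K^\times$. Hence $v=k^{-1}u=l'^{-1}\beta l$ lies in $\Oh_B^\times\cap\A_{K,f}^\times=\Oh_K^\times$. We get $[l']=[l][v]^{-1}$ and $\rho'\equiv v\rho\bmod n\Oh_B$. Since $\Oh_K$ is a direct summand of $\Oh_B$, the congruence holds modulo $n\Oh_K$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

(i) By compactness, any $f\in\cE_K$ factors through some $Y_n$, and \eqref{equiv} says that it is Galois equivariant. By Lemma \ref{embed}, $f$ is a regular function on a finite reduced closed $K$-subscheme of $Z_n$. This subscheme lies in a dense affine open subset, to which $f$ extends. The extension is a Fricke family with restriction $f$.

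(ii) The norm and the restriction of automorphisms define a continuous map $Y_K\to Y_E$. Pulling back $\cE_E$ gives elements of $\cE_K$, which come from Fricke families by (i). The point $(1,1)$ of the set $Y_n$ for $E$ has a free $\Gal(E_n/E)$-orbit, so every element of $E_n$ is a value $f(1,1)$ with $f\in\cE_E$. Hence the values of the pull-backs generate $KE^{ab}$. If $[E:\Q]>2$, then $[E^{ab}:E^c]$ is infinite by Lemma \ref{tori}(a),(b), and so is $[KE^{ab}:KE^c]$.

(iii) Let $x$ factor through a maximal $\Q$-torus $T'$, and let $C$ be the centre of the group. The Cartan involution attached to $x$ is trivial on $T'/C$, so $(T'/C)(\R)$ is compact and $T'/C$ splits over a CM field. By the hypothesis on $C$, so does $T'$. The reflex field $E(x)$ is therefore totally real or CM, and being in $K$ it lies in $E$. The points $[x,g]$ are rational over $E(x)^{ab}\subset E^{ab}$ by the definition of the canonical model. If $K\ne E$, apply Lemma \ref{tori}(b) to the kernel of the norm $T^K\to T^E$. \qed

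\section{About $\Lambda$-schemes}

We call a point \emph{$\psi$-cyclic} if a positive power of the map $\psi$ fixes it.

\begin{lemma}\label{contract}
Let $\psi$ be a Frobenius lift on a separated scheme of finite type over the localization of $\OO_K$ at $\fl\mid\ell$. Two $\psi$-cyclic $\OO_{\C_\ell}$-points with the same reduction are equal.
\end{lemma}

\begin{proof}
The points $z,z'$ are homomorphisms from one local ring $R$ to $\OO_{\C_\ell}$. Their distance $\delta=\sup_{f\in R}|z(f)-z'(f)|$ is attained on generators of an affine neighbourhood, so $\delta<1$. We have $\psi^*f\in f^q+\varpi R$, where $q=\#(\OO_K/\fl)$ and $\varpi$ is a uniformizer. So the distance of $\psi z$ and $\psi z'$ is at most $\max(\delta^q,|\varpi|\delta)$. Applying a power of $\psi$ that fixes both points gives $\delta=0$.
\end{proof}

The next lemma is essentially in \cite{BdS}.

\begin{lemma}\label{abelian}
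If $z$ is periodic, then $K(z)/K$ is abelian and $\psi_\fl z=[\fl]z$ for almost all $\fl$.
\end{lemma}

\begin{proof}
Let $Z$ be the finite set of Galois conjugates of points in the orbit of $z$. For almost all $\fl$, at every prime of $K(Z)$ above $\fl$, the points of $Z$ are integral and have distinct reductions. Then $\psi_\fl$ acts on $Z$ as the Frobenius element of that prime. Chebotarev's theorem and the commutativity of the $\psi_\fl$ finish the proof.
\end{proof}

\begin{lemma}\label{reduce}
It suffices to prove Theorem \ref{C} when $X$ is integral and normal, with nonempty geometrically reduced fibres, and all $\psi_\fl$ are dominant.
\end{lemma}

\begin{proof}
We may enlarge $N$, and replace $X$ by the reduced closure of its generic fibre. Let $X_i$ be the irreducible components. For suitable $N$, every fibre of $X_i$ is nonempty and lies in no other component. As $\psi_\fl$ is the identity on the space underlying $X_\fl$, it maps $X_i$ into $X_i$. The closure of the image is irreducible, contains the fibre of $X_i$ at $\fl$ and meets the generic fibre, so it is $X_i$. We may therefore treat each $X_i$ separately.

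Dominant maps lift to the normalization. After enlarging $N$ again, the normalization has geometrically reduced fibres, and the normalization map is an isomorphism at their generic points. The lift of $\psi_\fl$ agrees with Frobenius at these points, hence on the whole fibre, which is reduced and separated.
\end{proof}

From now on $X$ is as in Lemma \ref{reduce}, of relative dimension $d$. We need Lemma \ref{abelian} uniformly along a backward orbit. Since $X$ is not proper, the points of such an orbit need not be integral outside a fixed set of primes. The next lemma avoids this problem.

\begin{lemma}\label{uniform}
Let $g$ be a dominant $\OO_K$-endomorphism of $X$ commuting with all $\psi_\fl$. For almost all $\fl$ the following holds. Let $z\in X(\Qb)$ be $\psi_\fl$-cyclic. Suppose that for some $k$ the map $g^k$ is \'etale at $z$ and $g^kz$ is integral at all places above $\fl$. Then $\psi_\fl z=\sigma z$ for every Frobenius element $\sigma\in\Gal(\Qb/K)$ at $\fl$.
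\end{lemma}

\begin{proof}
The map $g$ is finite over a dense open set $V$. For almost all $\fl$, both $V$ and $g^{-1}(V)$ contain the set $\Sigma$ of generic points of $X_\fl$. Fix such an $\fl$. Finite maps preserve dimension, so $g^{-1}(\Sigma)=\Sigma$. By induction, every $g^k$ is finite over a neighbourhood of $\Sigma$.

Let $\nu:X'\to X$ be the normalization of $X$ in the extension of function fields defined by $g^k$. Then $g^k=\nu\circ\iota$, where $\nu$ is finite and $\iota:X\to X'$ is birational. Over a neighbourhood of $\Sigma$ the map $\iota$ is an isomorphism. Since $\psi_\fl$ is dominant and commutes with $g^k$, it induces an endomorphism $\psi'$ of $X'$ compatible with $\nu$ and $\iota$.

The fibre $X'_\fl$ has no embedded points because $X'$ is normal, and its generic points lie over $\Sigma$. Hence it is reduced, and $\psi'$ induces Frobenius on it, as it does at the generic points.

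As $\nu$ is finite, $\iota(z)$ is integral at the place belonging to $\sigma$. The points $\psi'\iota(z)$ and $\sigma\iota(z)$ are $\psi'$-cyclic and have the same reduction. So $\iota(\psi_\fl z)=\iota(\sigma z)$ by Lemma \ref{contract}.

Finally, $\iota$ is quasi-finite at $\sigma z$. By Zariski's main theorem it is an open immersion on a neighbourhood $U$ of that point. Since $X$ is integral and separated, $\iota^{-1}(\iota(U))=U$. Therefore $\psi_\fl z=\sigma z$.
\end{proof}

\section{A formal torus and a Galois representation}

Assume $d\ge1$. Choose a prime $\fp\nmid N$ with $K_\fp=\Q_p$ and an embedding $\Qb\subset\C_p$ inducing it. Put $g=\psi_\fp$. Let $W=W(\overline\F_p)\subset\C_p$, with Frobenius $\sigma_0$.

\subsection{Canonical coordinates}

The material of this subsection is known \cite{MS,Ka,Mo}; see also \cite[\S8]{AZ}. We include the short proofs.

Near a smooth point of $X_\fp$ take \'etale coordinates $t_i$ and write $g^*t_i=t_i^p+ph_i$. Modulo $p$ we have
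\[
p^{-d}g^*(dt_1\wedge\dots\wedge dt_d)=(t_1\cdots t_d)^{p-1}dt_1\wedge\dots\wedge dt_d+\text{(an exact form)}.
\]
This form is nonzero, since the Cartier operator maps it to $dt_1\wedge\dots\wedge dt_d$. Choose a smooth point $\bar y\in X(\F_{p^r})$ at which it does not vanish.

Let $A\cong W[[s_1,\dots,s_d]]$ be the completed local ring of $X_W$ at $\bar y$, with the Frobenius lift $\varphi=g\otimes\sigma_0$. The map $y\mapsto\sigma_0^{-1}\circ y\circ\varphi$ contracts $\Hom_W(A,W)$, by the estimate in Lemma \ref{contract}. Its fixed point is the unique lift $y\in X(W)$ of $\bar y$ with $g(y)=\sigma_0(y)$. Uniqueness gives $\sigma_0^ry=y$, hence $g^ry=y$.

Let $J\subset A$ be the ideal of $y$. Then $\varphi(J)\subset J$. By the choice of $\bar y$, the map $\varphi/p$ is a $\sigma_0$-linear bijection of $J/J^2$. Its fixed vectors therefore form a $\Z_p$-lattice of rank $d$ which spans $J/J^2$ over $W$.

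\begin{lemma}\label{coord}
The map $q\mapsto q-1$ identifies the group $Q=\{q\in1+J:\varphi(q)=q^p\}$ with this lattice.
\end{lemma}

\begin{proof}
For $q\in1+J$, the class of $q-1$ lies in the lattice exactly when $\varphi(q)/q^p\equiv1\bmod J^2$. Suppose that this congruence holds modulo $J^i$, with $i\ge2$. As $A/J^i$ is torsion free, $\varphi(q)/q^p=1+pa$ with $a\in J^i$. Replacing $q$ by $q(1+c)$, with $c\in J^i$, changes $a$ to $a+(\varphi/p-1)c$ modulo $J^{i+1}$. On $J^i/J^{i+1}$ the operator $\varphi/p$ is divisible by $p$, so exactly one class $c$ makes this vanish. Induction on $i$ gives existence and uniqueness.
\end{proof}

For a basis $q_i$ of $Q$ we get $A=W[[q_1-1,\dots,q_d-1]]$. So the residue disc $D\subset X(\OO_{\C_p})$ of $\bar y$ is the group of points of a formal torus with origin $y$ and character lattice $Q$.

Suppose that $\psi_\fa$ fixes $y$. Then it acts on $A$, preserves $J$ and commutes with $\varphi$, so it preserves $Q$. Since $Q\otimes_{\Z_p}W=J/J^2$, we obtain:
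\begin{equation}\label{lin}
\text{$\psi_\fa$ is a group endomorphism of $D$, determined by its differential at $y$.}
\end{equation}
Moreover this differential determines $\psi_\fa$ on all of $X$. Indeed $X$ is integral and separated, and $\operatorname{Spec}A\to X$ is dominant.

\subsection{The torsion points}

Let $\cT\cong(\Q_p/\Z_p)^d$ be the torsion subgroup of $D$.

\begin{lemma}\label{torsion}
The points of $\cT$ are algebraic and periodic. There is an integer $m$, divisible by $pN$, such that $K(\cT)/K$ is unramified outside $m$ and $\psi_\fa z=[\fa]z$ for all $z\in\cT$ and all $\fa$ prime to $m$.
\end{lemma}

\begin{proof}
The map $g^r$ acts on $Q$ as $p^r$ times an automorphism. So $y$ is an isolated fixed point of $g^r$ on $X_{\C_p}$, and is algebraic. For $z\in\cT$ there is a multiple $k$ of $r$ with $g^kz=y$. The map $g^k$ is an isogeny of $D$, hence \'etale at $z$, and so $z$ is algebraic too.

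The set $\Phi$ of fixed points of $g^r$ in $X(\OO_{\C_p})$ injects into $X(\F_{p^r})$ by Lemma \ref{contract}. The map $g$ has finite fibres on $X(\OO_{\C_p})$, because it is bijective on $X(\overline\F_p)$ and finite on completed local rings, being so modulo $p$. Thus $\{w\in X(\OO_{\C_p}):g^kw\in\Phi\}$ is finite. This set contains $z$ and is stable under all $\psi_\fa$, so $z$ is periodic.

Choose $m$ divisible by $pN$ such that for all $\fl\nmid m$:
\begin{itemize}
\item Lemma \ref{uniform} holds for $g$, and $y$ is integral above $\fl$;
\item $K(\cT[p])$ is unramified at $\fl$, and $\psi_\fl=[\fl]$ on the finite set $\cT[p]$.
\end{itemize}
For such $\fl$, a power of $\psi_\fl$ fixes $\cT[p]$ pointwise. By \eqref{lin} this power acts on $\cT$ through a matrix congruent to $1$ modulo $p$. So every $z\in\cT$ is $\psi_\fl$-cyclic, and Lemma \ref{uniform} gives $\psi_\fl z=\sigma z$ for every Frobenius element $\sigma$ at $\fl$. It follows that inertia acts trivially and that $\psi_\fl z=[\fl]z$. The case of general $\fa$ follows since the $\psi_\fl$ commute with the Galois action.
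\end{proof}

\section{Proof of Theorems \ref{C} and \ref{B}}

\subsection*{Theorem \ref{C}}

If $d=0$, then $X(\Qb)$ is finite. By Lemma \ref{abelian}, for suitable $m$ all $\psi_{(\beta)}$ with $\beta\in\OO_K\cap P_m$ are the identity.

Let $d\ge1$. Put $L=K(y)$ and $\Gamma=\Gal(K^{ab}/L)$, and enlarge the integer $m$ of Lemma \ref{torsion} so that $L\subset K_m$. On $\cT[p^k]$, each element of $\Gamma$ agrees with some $[\fl]$, and hence with a map $\psi_\fl$ fixing $y$. By \eqref{lin} we obtain a continuous representation
\[
\varrho:\Gamma\to\operatorname{Aut}(\cT)=\GL_d(\Z_p).
\]
For $\beta\in\OO_K\cap P_m$ the map $\psi_{(\beta)}$ fixes $y$. Under the identification $\Hom_{\Z_p}(Q,\C_p)=T_yX\otimes_L\C_p$, its differential is $\varrho([(\beta)])$.

On $K(\cT)$ we have $[(\beta)]=\prod_{\fl\mid m}[\beta_\fl]^{-1}$. For $\fl\mid m$ prime to $p$, the group $1+m\OO_{K_\fl}$ is pro-$\ell$ with $\ell\ne p$, so its image in $\GL_d(\Z_p)$ is finite. After replacing $m$ by a power, these images are trivial. The continuous homomorphism
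\[
\theta:1+m(\OO_K\otimes\Z_p)\to\GL_d(\Z_p),\qquad\theta(u)=\varrho([u])^{-1},
\]
then satisfies $\theta(\beta)=d_y\psi_{(\beta)}$ for all $\beta\in\OO_K\cap P_m$.

Every element of $P_m$ is a quotient of two such $\beta$. So in an $L$-basis of $T_yX$ we have $\theta(P_m)\subset\GL_d(L)$. Also $\theta$ is trivial on the units in $P_m$, since they generate the unit ideal. By Proposition \ref{trans}, after enlarging $m$, it is trivial on $T_0(\Q)\cap P_m$.

If now $\beta,\gamma\in\OO_K\cap P_m$ and $\pi(\beta)=\pi(\gamma)$, then $\psi_{(\beta)}$ and $\psi_{(\gamma)}$ have the same differential at $y$. Hence they are equal on $X$. \qed

\subsection*{Theorem \ref{B}: the upper bound}

Take $m$ from Theorem \ref{C} and $m'$ from Lemma \ref{tori}(c), so divisible that Lemma \ref{tori}(a) applies. We must show that each $[u]$ with $u\in U_{m'}\cap T_0(\A_f)$ fixes each periodic point $z$.

By Lemma \ref{abelian} there is a multiple $f$ of $m$ such that $K(z)\subset K_f$ and $\psi_\fa z=[\fa]z$ for all $\fa$ prime to $f$. Choose $\alpha\in T_0(\Q)\cap P_m$ with $\alpha\equiv u\bmod f$. Choose $\gamma\in\OO_K\cap P_f$ such that $\beta=\alpha\gamma$ is integral. Theorem \ref{C} gives $\psi_{(\beta)}z=\psi_{(\gamma)}z$, that is, $[(\alpha)]z=z$. On $K_f$ we have $[(\alpha)]=[u]^{-1}$, so $[u]$ fixes $z$.

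Thus $K(X)\subset K^cK_{m'}$. If $K$ is neither $\Q$ nor imaginary quadratic, then $T_0\ne1$, and $[K^{ab}:K^cK_{m'}]$ is infinite by Lemma \ref{tori}(a),(b).

\subsection*{Theorem \ref{B}: the converse}

Finite disjoint unions of $\Lambda$-schemes are $\Lambda$-schemes. The scheme $\operatorname{Spec}\OO_{K_m}[1/m]$, with its Artin symbols, gives $K_m$. The scheme $\mathbb G_m$, with $\psi_\fa(t)=t^{N\fa}$, gives $K\Q^{ab}$. It remains to obtain $K^c$ when $K$ contains a CM field.

Choose reflex norms $N_i:T\to T^{E_i}$ that embed $S$ in $\prod T^{E_i}$. Each $N_i$ kills a congruence subgroup of units. After enlarging the CM field $E_i$, it is therefore the algebraic part of a Hecke character $c_i$ with values in $E_i^\times$. By Casselman's theorem \cite[Thm.~6]{Sh71}, \cite[\S2.5]{CCO}, there is an abelian variety $A_i$ over $K$ with CM by $\OO_{E_i}$ and with character $c_i$.

By the main theorem of Complex Multiplication \cite[\S7]{ST}, the element $c_i(\fl)\in\OO_{E_i}$ lifts Frobenius at each good prime $\fl$, and $[t]$ acts on the torsion of $A_i$ as $c_i(t)N_i(t)^{-1}$. So $A_i$ extends to a $\Lambda$-scheme whose torsion points are periodic. If $[t]$ fixes the torsion of all $A_i$, then $\pi(t)\in S(\A_f)\cap\prod E_i^\times=S(\Q)$. Hence $[t]$ fixes $K^c$. \qed

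\appendix
\section{Logarithms of algebraic numbers}

We use the $p$-adic theorem of Waldschmidt and Masser \cite{Wa}, in the form of \cite[Thm.~1.6]{Da}, where the $p$-adic version is proved.

\begin{theorem}\label{WM}
Let $M$ be an $a\times b$ matrix of $p$-adic logarithms of algebraic numbers, of rank less than $ab/(a+b)$. Then there are subspaces $V\subset\Q^a$ and $V'\subset\Q^b$ with $v^tMv'=0$ for all $v\in V$, $v'\in V'$, and
\[
\dim V/a+\dim V'/b>1 .
\]
\end{theorem}

For semisimple $\theta$, the next proposition is a form of the theorem of Waldschmidt and Henniart on abelian $p$-adic representations \cite{He}. We also have to exclude a unipotent part.

\begin{proposition}\label{trans}
Let $p\mid m$ and let $\theta:1+m(\OO_K\otimes\Z_p)\to\GL_d(\Z_p)$ be a continuous homomorphism which is trivial on $\OO_K^\times\cap P_m$. Suppose that in some basis of $\C_p^d$ we have $\theta(P_m)\subset\GL_d(L)$ for a number field $L$. Then $\theta$ is trivial on $T_0(\Q)\cap P_{m'}$ for some multiple $m'$ of $m$.
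\end{proposition}

\begin{proof}
Work in the given basis, and let $\tau$ run over the $n=[K:\Q]$ embeddings of $K$ in $\C_p$. A continuous homomorphism of $p$-adic Lie groups is analytic. So after enlarging $m$, the logarithm is injective on the domain of $\theta$, and
\[
\theta(u)=\exp\Big(\sum_\tau B_\tau\log\tau(u)\Big)
\]
with commuting matrices $B_\tau$.

Let $s$ be large. Choose $s$ rational primes that split completely in the Galois closure of $K_m$ over $\Q$, and above each a prime of $K$ with generator $\alpha_j\in P_m$. Comparing valuations shows that the $ns$ numbers $\tau(\alpha_j)$ are multiplicatively independent. Their logarithms are thus linearly independent over $\Q$. Let $\Delta$ be the group generated by the $\alpha_j$. We claim:
\begin{itemize}
\item[$(*)$] If $\Delta'\subset\Delta$ has rank $b>n(n-1)$, the vectors $(\log\tau\alpha)_\tau$ with $\alpha\in\Delta'$ span $\C_p^n$.
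\end{itemize}
Indeed, a basis of $\Delta'$ gives an $n\times b$ matrix whose entries are linearly independent over $\Q$. By Theorem \ref{WM} its rank is at least $nb/(n+b)>n-1$.

\emph{The $B_\tau$ are semisimple.} Let $B'_\tau$ be their nilpotent parts. For $\alpha\in\Delta$, the matrix $\sum B'_\tau\log\tau(\alpha)$ is the logarithm of the unipotent part of $\theta(\alpha)$, so its entries lie in $L$. Each entry defines a homomorphism $\Delta\to L$, whose kernel has rank at least $s-[L:\Q]>n(n-1)$. By $(*)$ the corresponding entry of every $B'_\tau$ is zero.

\emph{Their eigenvalues are rational.} We now know that $\theta$ is a sum of characters $\chi(u)=\exp(\sum a_\tau\log\tau(u))$, with algebraic values on $P_m$. Consider the $(n+1)\times s$ matrix with rows $(\log\tau\alpha_j)_j$ and last row $(\log\chi(\alpha_j))_j$. Its rank is at most $n$, which is less than $(n+1)s/(n+1+s)$ for large $s$.

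Take $V$ and $V'$ from Theorem \ref{WM}; both are nonzero. By the independence of the $\log\tau\alpha_j$, no nonzero vector of $V$ has last coordinate zero. So $\dim V=1$, and $\dim V'>ns/(n+1)>n(n-1)$. Thus there are $b_\tau\in\Q$ such that $\sum(a_\tau-b_\tau)\log\tau(\alpha)$ vanishes on a subgroup of $\Delta$ of rank greater than $n(n-1)$. By $(*)$ we get $a_\tau=b_\tau$.

Let $e$ be a common denominator of the $a_\tau$. The algebraic character $\lambda=\prod\tau^{ea_\tau}$ of $T$ agrees with $\chi^e$ on $P_m$. It is therefore trivial on a subgroup of finite index in $\OO_K^\times$, and hence on $T_0$. For $\alpha\in T_0(\Q)\cap P_m$ we conclude that $\sum a_\tau\log\tau(\alpha)=e^{-1}\log\lambda(\alpha)=0$, so $\chi(\alpha)=1$.
\end{proof}

\end{document}
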